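\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\mi}{{\mathcal M}}
\newcommand{\Sg}{{\mathfrak S}}
\newcommand{\pa}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Flux vacua with given tadpole]{The number of flux vacua with given tadpole on moduli space of polarized Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The moduli space of polarized Calabi-Yau manifolds is usually noncompact, and its Weil-Petersson metric may be incomplete and have unbounded curvature. Lu and Sun~\cite{LS1} showed that the volume is nevertheless finite and the curvature integrable. They asked what geometric information the total curvature carries. The Chern-Weil integrals of the metric were later proved to be rational~\cite{LS2,LD}.

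The main proposal for what these integrals measure comes from string theory. Let $\mi$ be a moduli space of Calabi-Yau threefolds $X$ with $b_1=0$ and $k=b_3\geq4$. Let $\mi_{1,1}$ be the moduli stack of elliptic curves $Y$. The lattices $H^3(X,\Z)\otimes H^1(Y,\Z)$, modulo torsion, form a variation of Hodge structure of weight four on $S=\mi\times\mi_{1,1}$, polarized by an even unimodular form $Q$. A {\it flux vacuum} is a point of $S$ together with an integral class $v$ whose $(3,1)$ part vanishes there. Its {\it tadpole} is $\Q(v)=\frac12Q(v,v)$. Let $\N(L)$ be the number of connected components of the set of vacua with tadpole $L$. Let $\mathcal I(L)$ be the number of nondegenerate vacua with tadpole $L$, counted with signs.

Ashok, Denef and Douglas~\cite{AD,DD} replaced the lattice by a continuum. They predicted that the number of vacua with tadpole at most $L$ is asymptotic to $\frac{(2\pi L)^k}{k!}\int_S\Theta$, for a density $\Theta$ built from the Weil-Petersson geometry. For the signed count, $\Theta$ is replaced by the top Chern form of $TS\otimes F^4$. Douglas, Shiffman and Zelditch~\cite{DSZ} proved this over compact subsets of $S$, and Tayou and Tholozan~\cite{TT} proved general equidistribution theorems over compact subsets. On the whole of $S$, the finiteness of $\N(L)$ is a theorem of Bakker, Grimm, Schnell and Tsimerman~\cite{BGST}. Polynomial growth was conjectured by Grimm and Monnee~\cite{GM}. For degree estimates of Hodge loci, see Urbanik~\cite{U}.

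In this paper we find the asymptotic behavior of $\N(L)$ on the whole moduli space, for each individual value of $L$ and any number of moduli. Let $\mathfrak c_d(L)$ be the Ramanujan sum, and let $\sigma_j(L)=\sum_{d|L}d^j$.

\begin{theorem}\label{main}
There are a nonzero polynomial $P$ of degree at most $h^{2,1}$, a real number $\iota$, and $\delta>0$ such that
\begin{align*}
\N(L)&=\frac{(2\pi)^kL^{k-1}}{(k-1)!}\sum_{d\geq1}\frac{\mathfrak c_d(L)}{d^k}\,P\Big(\log\frac L{d^2}\Big)+O(L^{k-1-\delta}),\\
\mathcal I(L)&=\iota\,\frac{(2\pi)^k}{(k-1)!\,\zeta(k)}\,\sigma_{k-1}(L)+O(L^{k-1-\delta}).
\end{align*}
In particular $\N(L)\sim c\,\sigma_{k-1}(L)(\log L)^{\deg P}$ with $c>0$.
\end{theorem}

Thus the signed count follows the coefficients of the Eisenstein series of weight $k$. The polynomial $P$ is the sum of $\int_S\Theta$ and a boundary term. In \S\ref{ex} we show that the boundary term can change the constant, and even the order of growth.

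\begin{theorem}\label{examples}
{\rm(1)} Let $\dim\mi=1$ and let the local monodromy be unipotent. At each point of maximal unipotent monodromy let $e$ be the index of $N:{\rm Gr}_1\to{\rm Gr}_{-1}$ on the integral lattice, the weights being centered at $0$. Then
\[
P=\int_S\Theta+\frac{\sum e}{288},\qquad
\iota=\frac{\deg H^{3,0}-\deg H^{2,1}}{24}-\frac{\sum e}{288}.
\]
For the mirror quintic, $\mathcal I(L)=-\frac{37}6\sigma_3(L)+O(L^{3-\delta})$, whereas the curvature integral alone gives $-2\sigma_3(L)$.

{\rm(2)} There is a family of Calabi-Yau threefolds with $h^{2,1}=2$ for which $\N(L)\sim c\,\sigma_5(L)\log L$ with $c>0$.
\end{theorem}

Theorem~\ref{main} is a case of the following result, which also covers Calabi-Yau fourfolds. (The notations are in \S\ref{pre}.)

\begin{theorem}\label{general}
Let $V$ be a polarized integral variation of Hodge structure of even weight and rank $b\geq5$ on a smooth quasi-projective variety $S$ of dimension $m$. Assume that the $(-1)$-eigenbundle of the Weil operator has rank $2m$. Then there is $\delta>0$ such that
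\[
\N^\pm(L)=\V(L)\Big(\Sg(L)\int_S\Theta^\pm+\sum_{d\geq1}B^\pm_d(L;\log L)\Big)+O(L^{b/2-1-\delta})
\]
and $\N(L)=\N^+(L)+\N^-(L)+O(L^{b/2-1-\delta})$. Here $B_d^\pm(L;Y)$ is a polynomial in $Y$ of degree less than $m$. Its coefficients are $O(d^{-4/3})$ and depend only on $L$ modulo $d$. Furthermore:
\begin{enumerate}
\item $B_d^+-B_d^-$ does not depend on $Y$.
\item Write $B^\pm=B_1^\pm$. Then $B^++B^-$ is zero or has positive leading coefficient, and its degree is given by Proposition~\ref{volume}. If $Q$ is even and unimodular, $B_d^\pm(L;Y)=A_d(L)B^\pm(Y-2\log d)$.
\item If $N^3=0$ for every logarithm $N$ of a local monodromy, then all $B_d^\pm$ vanish.
\end{enumerate}
\end{theorem}

For Theorem~\ref{main}, the lattice is a sum of $k$ hyperbolic planes. So $A_d(L)=\mathfrak c_d(L)d^{-k}$ and $\Sg(L)=\sigma_{1-k}(L)/\zeta(k)$, and we take $P=\int_S\Theta+B^++B^-$. The density $\Theta$ is positive by the local Torelli theorem.

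\begin{rem}
The terms with $d>1$ have mean zero in $L$, so summation gives
\[
\sum_{L\leq X}\N(L)=\int_0^X\V(L)\Big(\int_S\Theta+(B^++B^-)(\log L)\Big)dL+O(X^{b/2-\delta}).
\]
In weight two, vacua are Hodge classes and (3) applies. This gives the rank one case of the global count conjectured in~\cite{TT}. For curves and $h^{2,0}=1$, that count is due to Tayou~\cite{T}.
\end{rem}

\begin{rem}
The coefficients of $B^\pm$ are convergent integrals over the boundary, which we evaluate in closed form only in Theorem~\ref{examples}(1). We do not know whether $\iota$ is always rational. All statements concern $L\to\infty$ for a fixed family.
\end{rem}

The proof rests on a frame for the Hodge norm which is smooth up to infinity (\S\ref{norm}). It refines the Siegel set theorem of Bakker, Klingler and Tsimerman~\cite{BKT}; compare the Borel-Serre spaces of Kato and Usui~\cite{KU}. Near infinity some coordinates of a flux take only a few integer values. We sum over these and integrate over the others (\S\ref{vol}, \S\ref{count}). This slicing, and the possibility that a cusp contributes to the main term, are familiar from the counting of reducible orbits~\cite{BS,SSSV}. Families of vacua at large complex structure in which some fluxes vanish appear in the physics literature~\cite{MPW}.

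\section{Preliminaries}\label{pre}

Let $V$ have weight $2n$ and polarization $Q$. Multiplying $Q$ by $2$ if necessary, we assume it is even, and we put $\Q(v)=\frac12Q(v,v)$. We assume that $S$ is the complement of a normal crossing divisor in a projective manifold $\overline S$, with unipotent local monodromy. This holds on a finite \'etale cover. In general, and for orbifolds, we count on such a cover and divide by its degree.

Let $C$ be the Weil operator, $h(u,v)=Q(u,Cv)$ the Hodge norm, and $V_\R=V^+\oplus V^-$ the eigenspace decomposition of $C$. Let $E$ be the sum of the $H^{p,2n-p}$ with $p-n$ positive and odd. The form $Q$ identifies $V^-$ with $E^*$ and so orients it. In the Calabi-Yau cases $E=H^{3,1}=TS\otimes F^4$.

A {\it real vacuum} is a pair $(s,v)$ with $v\in V_s^+$, and a {\it vacuum} is one with $v$ integral. In a flat frame put $\Phi=\frac12h^{-1}dh$. This matrix of $1$-forms is $h$-symmetric and exchanges $V^+$ and $V^-$. At a real vacuum, the derivative of the component $v^-$ of the flat section $v$ is
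\[
\Phi v:T_sS\to V_s^-.
\]
The vacuum is {\it nondegenerate} if the $2m$-form $\det\Phi v$ is not zero, and its {\it sign} is the sign of this form. Let $\N^\pm(L)$ be the number of nondegenerate vacua of sign $\pm$ with $\Q=L$, and let $\mathcal I=\N^+-\N^-$. Writing $t^\pm=\max(\pm t,0)$, we define
\[
\Theta^\pm=\int_{V_s^+}e^{-\pi h(v,v)}(\det\Phi v)^\pm\,dv,\qquad\Theta=\Theta^++\Theta^-.
\]
By Wick's formula, $\Theta^+-\Theta^-$ is the Chern form $c_m(E)$ (cf.~\cite{AD,DSZ}).

Lebesgue measure on $V_\R$ is normalized by the lattice. We write $\int_{\Q=L}$ for integration against $dv/d\Q$, and use the same notation on affine subspaces. Put
\begin{gather*}
\V(L)=\frac{(2\pi)^{b/2}L^{b/2-1}}{\Gamma(b/2)\,|\det Q|^{1/2}},\\
A_d(L)=\sum_{j\in(\Z/d)^*}\ \operatorname*{mean}_{v\bmod d}\ e^{2\pi\sqrt{-1}\,j(\Q(v)-L)/d},\qquad\Sg(L)=\sum_{d\geq 1}A_d(L).
\end{gather*}
By the area formula, the fluxes of real vacua of sign $\pm$ over a region $U\subset S$ with $\Q\leq X$ have volume $\int_0^X\V\cdot\int_U\Theta^\pm$, counted with multiplicity.

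``Definable'' means definable in the o-minimal structure $\R_{\rm an,exp}$. In a definable family the number of connected components is bounded~\cite{vdD}. For a definable family of subsets of the unit cube of dimension at most $j$, the $j$-dimensional area is bounded, and each member meets $O(\kappa^{-j})$ cubes of a grid of mesh $\kappa$~\cite{YC}. The first lemma is Davenport's principle (cf.~\cite{BW}).

\begin{lemma}\label{dav}
Let $f$ belong to a fixed definable family of functions on $\R^N$ with $|f|\leq1$. If $f$ is supported in a box with sides $R_1,\dots,R_N\geq R\gg1$, then $\sum_{\Z^N}f=\int f+O(R_1\cdots R_N/R)$.
\end{lemma}

{\bf Proof.} On each line parallel to an axis, $f$ is monotone on boundedly many intervals. So its sum and its integral along the line differ by $O(1)$. Replace the sums by integrals one variable at a time. \qed

\begin{lemma}\label{birch}
There is $\delta_0>0$ with the following property. If $f$ belongs to a fixed definable family, $|f|\leq1$, and $f$ is supported in $|v|\leq L^{1/2+\delta_0}$, then
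\[
\sum_{v\in V_\Z,\ \Q(v)=L}f(v)=\Sg(L)\int_{\Q=L}f+O(L^{b/2-1-\delta_0}).
\]
\end{lemma}

{\bf Proof.} Let $R=L^{1/2+\delta_0}$. Since $b\geq5$, Birch's theorem~\cite[Theorem 1]{B} gives the formula for the characteristic function of a box in $[-R,R]^b$, with error $O(R^{b-2-\delta'})$ for some $\delta'>0$. The estimate is uniform in $L$, and its proof is uniform in the box.

By integrating over superlevel sets, we may assume that $f$ is the characteristic function of a subset $Z$ of the quadric. Use cubes of side $\kappa R$, where $\kappa=R^{-\delta'/2b}$. For small $\delta_0$ we have $\kappa R=o(\sqrt L)$, while $|\nabla\Q|\gg\sqrt L$ on the quadric. So a cube meeting both $Z$ and its complement in the quadric lies within $O(\kappa R)$ of the frontier of $Z$. The frontier has dimension at most $b-2$. Hence there are $O(\kappa^{2-b})$ such cubes, each of measure $O((\kappa R)^{b-1}L^{-1/2})$. The total error is $O(\kappa R^{b-1}L^{-1/2}+\kappa^{-b}R^{b-2-\delta'})$, which is acceptable for small $\delta_0$. \qed

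\section{The Hodge norm at infinity}\label{norm}

Cover $\overline S$ by finitely many small charts in which $S=\Delta^{*l}\times\Delta^{m-l}$. Denote the coordinates by $q_j=e^{2\pi\sqrt{-1}z_j}$ and $w$, where $z_j=x_j+\sqrt{-1}y_j$. Let $N_j$ be the monodromy logarithms. After rescaling the coordinates, we fix a definable Lipschitz partition of unity on $\overline S$ whose member $\chi$ in each chart is supported in $y_j>1$, $|w_j|<1$. By the nilpotent orbit theorem~\cite{Sch}, $C$ is definable on the region $0\leq x_j\leq1$, $y_j\geq1$, $|w_j|\leq1$.

In what follows, a {\it monomial} has nonnegative integer exponents.

\begin{prop}\label{frame}
The region above is a finite union of sets with disjoint interiors, called cones. On each cone the following hold, after reordering the $z_j$.
\begin{enumerate}
\item $y_1\geq\dots\geq y_l\geq y_{l+1}:=1$. The cone has coordinates $(\tau,x,w)$ with $\tau\in(0,1]^l$, in which every $(y_{j+1}/y_j)^{1/2}$ is a monomial in $\tau$, and $1/y_1\leq\tau_1\cdots\tau_l$.
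\item $V_\Z$ has a basis divided into blocks $\mu=-\bar\nu,\dots,\bar\nu$ of sizes $b_\mu=b_{-\mu}$, where only $b_0$ may be zero. If $W_\mu$ is the span of the blocks up to $\mu$, then its $Q$-orthogonal complement is $W_{-\mu-1}$.
\item There are functions $\lambda_\mu=\lambda_{-\mu}^{-1}$ such that each $\lambda_\mu/\lambda_{\mu+1}$ is a nonconstant monomial in $\tau$, and
\[
h(v,v)=|gv|^2,\qquad g=\lambda a,\qquad\lambda={\rm diag}(\lambda_\mu).
\]
Here $a$ is block upper triangular, and is smooth and invertible up to $\tau\in[0,1]^l$. If $(N_1+\dots+N_j)^3=0$ for all $j$, then $\lambda_{\bar\nu}\leq y_1$.
\item In the coordinates $u=gv$, the space $V^+$ is given by $u_{-\mu}=u_\mu$ for $\mu\geq1$, and $u_0\in\R^{p_0}$, a fixed subspace of $\R^{b_0}$.
\end{enumerate}
Statements {\rm(1)--(3)} hold in any weight.
\end{prop}

The proof is given in the Appendix. We fix a cone and put $ds=\frac{d\tau_1}{\tau_1}\cdots\frac{d\tau_l}{\tau_l}\,dx\,dw$. A {\it face} is a set on which some of the $\tau_i$ are zero. In the coordinates $u$,
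\begin{equation}\label{Phi}
\Phi=d\log\lambda+{\rm Sym}(\lambda\,da\,a^{-1}\lambda^{-1}).
\end{equation}
As in~\cite{LS1}, the Schwarz lemma bounds the Hodge metric by the Poincar\'e metric~\cite{GS}, so
\begin{equation}\label{schwarz}
\|\Phi(\pa/\pa x_j)\|\ll1/y_j.
\end{equation}

The {\it level} of $v$ is the least $\nu\geq0$ with $v\in W_\nu$. Write $v=(v_{\leq0},v_+)$, where $v_+$ collects the positive blocks. For a given level $\nu$ we put
\[
b_+=\sum_{\mu\geq1}b_\mu,\qquad r=\sum_{\mu>\nu}b_\mu,\qquad\lambda_\nu=\prod_i\tau_i^{-\alpha_i}.
\]
A real vacuum of level $\nu$ has $u_\mu=0$ for $|\mu|>\nu$. Since $v=a^{-1}\lambda^{-1}u$, the condition $\Q\leq3L$ puts $v$ in the box
\begin{equation}\label{box}
|v_\mu|\leq R_\mu,\qquad R_\mu=\begin{cases}C_0\sqrt L/\lambda_\mu,&|\mu|\leq\nu,\\ C_0\sqrt L\,\lambda_\nu,&\mu<-\nu.\end{cases}
\end{equation}
Let $\Xi=\prod_{\mu\leq0}R_\mu^{b_\mu}$ and $\beta=\lambda_\nu/\sqrt L$. Then
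\begin{equation}\label{boxvol}
\Xi\prod_{\mu=1}^\nu R_\mu^{b_\mu}\asymp L^{b/2}\beta^r.
\end{equation}
If $v$ is integral and $\nu\geq1$, then $v_\nu\neq0$ forces $\beta\ll1$.

\begin{lemma}\label{delta}
For real vacua of level $\nu$,
\[
\det\Phi v=\prod_{\mu>\nu}(\lambda_\nu/\lambda_\mu)^{b_\mu}\,\Delta_\nu(s,u)\,ds,
\]
where $\Delta_\nu$ is a homogeneous polynomial of degree $2m$ in $u$ whose coefficients are smooth up to the faces. Moreover:
\begin{enumerate}
\item $\Delta_\nu$ is divisible by $\tau_j$ whenever $\alpha_j=0$;
\item the coefficients of $\Delta_{\bar\nu}$ are $O(\tau_1\cdots\tau_l)$;
\item if $\lambda_{\bar\nu}\leq y_1$, then $\Delta_\nu$ vanishes on every face.
\end{enumerate}
\end{lemma}

{\bf Proof.} Take the columns of $\Phi v$ along $\tau_i\pa/\pa\tau_i$, $\pa/\pa x_j$ and the real $w$ directions. Take as rows the negative blocks and the part of block $0$ in $V^-$. By~\eqref{Phi}, the rows in a block $-\mu<-\nu$ are
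\begin{equation}\label{deep}
\frac{\lambda_\nu}{\lambda_\mu}\cdot\frac12\sum_{|\mu'|\leq\nu}\frac{\lambda_{-\nu}}{\lambda_{\mu'}}(da\,a^{-1})_{-\mu,\mu'}\,u_{\mu'}.
\end{equation}
We divide these rows by $\lambda_\nu/\lambda_\mu$. The resulting {\it normalized matrix} is smooth, and $\Delta_\nu$ is a constant multiple of its determinant.

If $\alpha_j=0$, then no $\lambda_\mu$ with $|\mu|\leq\nu$ depends on $\tau_j$. The column $\tau_j\pa/\pa\tau_j$ is then divisible by $\tau_j$, which proves (1). By~\eqref{schwarz}, the normalized $x_1$ column is $O(|u|\lambda_{\bar\nu}/(\lambda_\nu y_1))$. This proves (2) and, together with (1), also (3). \qed

\begin{lemma}\label{jac}
Fix $v_+$ of level $\nu\geq1$. The real vacua with this $v_+$ are parametrized by $s$ and $u_0\in\R^{p_0}$, and $\Q=|u_+|^2+\frac12|u_0|^2$. The map $(s,u_0)\mapsto v_{\leq0}$ has Jacobian $|F|\,ds\,du_0$, where
\[
F=c(s)\,\lambda_\nu^r\prod_{\mu=1}^\nu\lambda_\mu^{b_\mu}\;\Delta_\nu(s,u)
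\]
and $c$ is smooth and positive up to the faces.
\end{lemma}

{\bf Proof.} Since $g$ is triangular, $u_+$ depends only on $s$ and $v_+$. This gives the parametrization. Differentiating $v^-=0$ gives $(dv)^-=-\Phi v$, with $dv\in W_0$. The projection $W_0\to V^-$ is onto, and its kernel is $\R^{p_0}$. On the orthogonal complement of the kernel it multiplies volumes by $2^{-b_+/2}$. So the Jacobian is $2^{b_+/2}|\det\Phi v|$ for the Hodge volume of $W_0$. That volume is Lebesgue measure times $|\det g|_{W_0}|$, which is $\prod_{\mu\geq1}\lambda_\mu^{-b_\mu}$ times a smooth positive function. Now apply Lemma~\ref{delta}. \qed

In particular, where $\Q\leq3L$ we have
\begin{equation}\label{Fbound}
|F|\ll\Xi\,L^{-p_0/2}\prod_{\alpha_j=0}\tau_j.
\end{equation}
If $\nu=\bar\nu$, the last product may be replaced by $\tau_1\cdots\tau_l$.

\section{The volume of the set of vacua}\label{vol}

In this section $1\leq\nu<\bar\nu$, so that $r\geq1$. Fix an integer $K$. For a real function $\phi$ on $\Z^{b_+}$, periodic modulo $K$, let
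\[
M_\phi^\pm(X)=\sum_{v_+\text{ of level }\nu}\phi(v_+)\int_{\Q\leq X}\chi F^\pm\,ds\,du_0.
\]

\begin{prop}\label{volume}
There are $0<\delta_1<1/4$ and polynomials $\mathsf b_\phi^\pm$ of degree less than $l$, linear in $\phi$, such that for all $X>0$
\[
M_\phi^\pm(X)=\int_0^X\V(Y)\,\mathsf b_\phi^\pm(\log Y)\,dY+O(\sup|\phi|\,X^{b/2-\delta_1}).
\]
If $\chi\Delta_\nu$ vanishes on every face, then $\mathsf b_\phi^\pm=0$. Otherwise let $\gamma$ be the largest codimension of a face on which it is not identically zero. Then $\mathsf b_1^++\mathsf b_1^-$ has degree $\gamma-1$ and positive leading coefficient. In all cases $\mathsf b_\phi^+-\mathsf b_\phi^-$ is constant.
\end{prop}

{\bf Proof.} By linearity we may assume $0\leq\phi\leq1$. We may also assume $X\geq2$. Let $\varepsilon=X^{-1/2}$. Rescaling $u$ by $\varepsilon$, we get
\begin{equation}\label{riesz}
\frac1X\int_0^XM_\phi^\pm(Y)\,dY=X^{b/2}\int G(s,\varepsilon\lambda_\nu)\,ds,
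\end{equation}
where, with $\beta_\mu=\beta\lambda_\mu/\lambda_\nu$,
\begin{align*}
G(s,\beta)&=\beta^r\prod_{\mu=1}^\nu\beta_\mu^{b_\mu}\sum_{v_+\text{ of level }\nu}\phi(v_+)\,\psi\big(s,(\beta_\mu(av)_\mu)_{1\leq\mu\leq\nu}\big),\\
\psi(s,u_+)&=\chi(s)c(s)\int\big(1-|u_+|^2-\tfrac12|u_0|^2\big)^+\Delta_\nu^\pm\,du_0.
\end{align*}
We regard $\beta$ as an independent variable. The function $\psi$ is Lipschitz up to the faces and has bounded support in $u_+$. So $G=O(\beta^r)$, and $G=0$ unless $\beta\ll1$.

The sum over $v_\mu$ is a Riemann sum of mesh $\beta_\mu$. On a face where $\beta_\mu=0$, we define $G$ by replacing this sum with the corresponding integral and averaging $\phi$ over $v_\mu$. Let $\mathcal R_i$ denote restriction to $\tau_i=0$. The meshes which depend on $\tau_i$ are $O(\tau_i)$. In the remaining variables, the arguments of $\psi$ change by $O(\tau_i)$ under $\mathcal R_i$, since $a$ is smooth and triangular. Hence
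\begin{equation}\label{lip}
|G-\mathcal R_iG|\ll\tau_i\beta^r.
\end{equation}

Write $G=\sum_IG_I$, where
\[
G_I=\prod_{i\in I}\mathcal R_i\prod_{i\notin I}(1-\mathcal R_i)\,G,\qquad I\subset\{1,\dots,l\}.
\]
Then $G_I$ is independent of $\tau_i$ for $i\in I$, and $|G_I|\ll\beta^r\prod_{i\notin I}\tau_i^{1/l}$ by~\eqref{lip}. By Lemma~\ref{delta}(1), $G_I=0$ unless $\alpha_i>0$ for all $i\in I$.

For $I=\emptyset$ we use $\beta^r\ll(\varepsilon\lambda_\nu)^\delta$ with $\delta$ small, and find a contribution $O(\varepsilon^\delta)$ to the integral in~\eqref{riesz}. For $I\neq\emptyset$ we integrate over the $\tau_i$, $i\in I$, keeping $\beta=\varepsilon\lambda_\nu$ fixed. The contribution is
\begin{equation}\label{poly}
\frac1{(|I|-1)!\prod_{i\in I}\alpha_i}\int_{T>0}G_I\,T^{|I|-1}\,\frac{d\beta}\beta\prod_{j\notin I}\frac{d\tau_j}{\tau_j}\,dx\,dw,
\end{equation}
where $T=\log(\beta/\varepsilon)+\sum_{j\notin I}\alpha_j\log\tau_j$. Where $T<0$ we have $|T|^{|I|-1}\ll e^{-\delta T}$. So dropping the condition $T>0$ costs $O(\varepsilon^\delta)$, and what remains is a polynomial in $\log X$ of degree at most $|I|-1$. Since $M_\phi^\pm$ is nondecreasing, the formula for $M_\phi^\pm$ follows from~\eqref{riesz} by taking difference quotients with step $X^{1-\delta/4}$.

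If $\chi\Delta_\nu$ vanishes on all faces, every $G_I$ with $I\neq\emptyset$ is zero. Otherwise take $\phi=1$ and add the two signs. Then $G_I=0$ for $|I|>\gamma$. For $|I|=\gamma$, $G_I$ is the restriction of $G$ to the face, so it is nonnegative. It is not identically zero for some such $I$, because for small $\beta$ the Riemann sum is close to a positive integral. This gives the degree and the leading coefficient.

It remains to prove that the signed function $G$, defined with $\Delta_\nu$ in place of $\Delta_\nu^\pm$, vanishes on each face $\tau_i=\tau_j=0$ with $\alpha_i,\alpha_j>0$. Group the blocks $|\mu|\leq\nu$ into classes according to the exponents of $\tau_i$ and $\tau_j$ in $\lambda_\mu$. On the face, by~\eqref{Phi} and~\eqref{deep}, the rows in each class involve only the components of $u$ in that class. The rows below $-\nu$ involve only the class of $-\nu$.

Let $\xi=\alpha_j\tau_i\pa/\pa\tau_i-\alpha_i\tau_j\pa/\pa\tau_j$. On the face $\xi a=0$, and $\xi\log\lambda$ is a scalar on each class. This scalar is zero on the classes of $0$ and $-\nu$. So $\xi$ annihilates the rows of these two classes and the rows below $-\nu$.

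For any other negative class, the rows are $\Phi'u'$, where $\Phi'$ is a symmetric matrix of $1$-forms and $\Phi'(\xi)$ is a scalar. The vector $u'$ occurs in no other row. It is integrated rather than summed, against a radial weight. By Wick's formula, the wedge product of these rows integrates to a multiple of ${\rm Pf}(\Phi'\wedge\Phi')$, or to zero if their number is odd. The contraction of $\Phi'\wedge\Phi'$ with $\xi$ is $[\Phi'(\xi),\Phi']=0$. Thus the averaged form of top degree is annihilated by $\xi$, and so it is zero. \qed

\section{Counting the vacua}\label{count}

In this section we prove Theorem~\ref{general}. We make the cones disjoint by removing parts of their walls, and fix a cone, a level $\nu$ and a sign. We use small constants $\eta'\ll\eta\ll\delta_0$, with $\eta'$ also small compared to $\delta_1$. An error $O(L^{b/2-1-\delta})$ with some $\delta>0$ is called {\it negligible}.

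Let $\vartheta(t)=\min(1,t^+)$. For the indices with $\alpha_i>0$, put
\[
\vartheta_i=\vartheta\big(\log(L^{-\eta}/\tau_i)\big),\qquad\chi_i=\vartheta_i\prod_{j<i}(1-\vartheta_j),\qquad\chi_0=\prod_j(1-\vartheta_j).
\]
These weights add up to one. Let $f_i(v)=\sum\chi(s)\chi_i(s)$, summed over the $s$ in the cone for which $(s,v)$ is a nondegenerate real vacuum of the given level and sign. The $f_i$ form a bounded definable family. We must evaluate $\sum_{\Q(v)=L}f_i(v)$.

\begin{lemma}\label{bulk}
Up to a negligible error, $\sum_{\Q=L}f_0$ equals $\V(L)\Sg(L)\int\chi\Theta^\pm$ if $\nu=\bar\nu$, the integral being over the cone. If $\nu<\bar\nu$, it is negligible.
\end{lemma}

{\bf Proof.} On the support of $\chi_0$ we have $\lambda_\nu\ll L^{O(\eta)}$. By~\eqref{box}, Lemma~\ref{birch} applies. If $\nu<\bar\nu$, then $f_0$ is supported in a proper subspace and its integral is zero. If $\nu=\bar\nu$, then by homogeneity $\int_{\Q=L}f_0=\V(L)\int\chi\chi_0\Theta^\pm$. By Lemma~\ref{delta}(2), $\Theta$ is integrable and $\int(1-\chi_0)\Theta\ll L^{-\eta}$. \qed

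Now let $i\geq1$. Then $\nu\geq1$, and on the support of $\chi_i$ we have $\tau_i\leq L^{-\eta}$ and $\lambda_\nu\geq L^\eta$. Define
\[
\rho_d(v_+)=\sum_{j\in(\Z/d)^*}\ \operatorname*{mean}_{v_{\leq0}\bmod d}\ e^{2\pi\sqrt{-1}\,j(\Q(v)-L)/d},
\]
and put $\rho=\sum_d\rho_d$ and $\rho^*=\sum_d|\rho_d|$. The form $\Q$ is affine in the negative blocks, with a linear part that depends injectively on $v_+$ alone. So there is a fixed $K$ such that $\rho_d(v_+)=0$ unless $d'=d/\gcd(d,K)$ divides $v_+$. Since $Q$ is nondegenerate on block $0$, the Gauss sum estimate gives
\begin{equation}\label{rho}
\rho_d(d'v_+)=\phi_d(v_+),\qquad\phi_d\text{ periodic modulo }K,\qquad|\phi_d|\ll d^{1-b_0/2}.
\end{equation}
If $Q$ is unimodular, we may take $K=1$. Then $\phi_d=d^{b_+}A_d(L)$, because the mean of $\rho_d$ is $A_d(L)$.

For $\theta\leq1$, summing over the integral $v_+$ in the box~\eqref{box} with $0<|v_\nu|\leq\theta R_\nu$, we have
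\begin{equation}\label{star}
\Xi\sum\rho^*(v_+)\ll\theta L^{b/2}\sum_{d\ll1/\beta}(\beta d)^rd^{1-b/2}\ll
\begin{cases}\theta L^{b/2},&\nu=\bar\nu,\\ \theta L^{b/2}\beta^{1/3},&\nu<\bar\nu.\end{cases}
\end{equation}
Indeed, only $d'\leq R_\nu$ can occur. For such $d$, the number of $v_+$ divisible by $d'$ is $O(\theta\prod_{\mu=1}^\nu(R_\mu/d)^{b_\mu})$. Now use~\eqref{boxvol}, \eqref{rho} and $b=b_0+2b_+\geq5$.

We divide the part of the cone where $\beta\ll1$ into $O(\log^\nu L)$ definable {\it groups}. In each group $\lambda_1,\dots,\lambda_\nu$ vary by at most a factor $2$, so the box~\eqref{box} may be taken fixed.

\begin{lemma}\label{slice}
Let $f$ belong to a fixed bounded definable family. Suppose that $f$ is supported in the box of a group with $\lambda_\nu\gg L^\eta$. Then, summing over $v$ and $v_+$ of level $\nu$,
\[
\sum_{\Q(v)=L}f(v)=\sum_{v_+}\rho(v_+)\int_{\Q=L}f(\,\cdot\,,v_+)+O(L^{b/2-1-\eta}).
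\]
\end{lemma}

{\bf Proof.} Fix $v_+$. The blocks $-\nu$ and $\nu$ are in duality. So there is a coordinate $t$ of $v_{-\nu}$ such that $\Q=ct+\Q'(t')$, where $t'$ denotes the other coordinates of $v_{\leq0}$, and $c$ is an integer with $0<|c|\ll R_\nu$. The solutions of $\Q=L$ correspond to the $t'$ with $\Q'(t')\equiv L$ modulo $c$. Since $\rho_d(v_+)=0$ unless $d$ divides $c$, the proportion of residue classes with this property is $\rho(v_+)/|c|$.

All sides of the box of $t'$ are $\gg\sqrt L\gg|c|$, and its volume is $O(\Xi/(\sqrt L\lambda_\nu))$. We apply Lemma~\ref{dav} in each residue class. This gives the stated main term, with error $O(\rho^*(v_+)\,\Xi/(L\lambda_\nu))$. Now sum over $v_+$ using~\eqref{star}. \qed

Put $\ell(v_+,X)=\int_{\Q=X}f_i(\,\cdot\,,v_+)$. We show that it varies slowly with $X$, the weights $\chi_i$ being kept fixed.

\begin{lemma}\label{stable}
Let $\kappa=L^{-7\eta'}$. Uniformly for $L\leq X\leq(1+\kappa)L$,
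\[
\sum_{v_+}\rho^*(v_+)\,|\ell(v_+,X)-\ell(v_+,L)|\ll L^{b/2-1-\eta'}(\log L)^{O(1)}.
\]
\end{lemma}

{\bf Proof.} Split $\chi_i$ into two parts by means of the factor
\[
\vartheta'=\vartheta\big(\log(\lambda_\nu|v_\nu|L^{\eta'-1/2})\big).
\]

Consider first the part with $1-\vartheta'$, in one group. At a real vacuum, the vector $g^{-1}u_{\leq0}$ lies in $W_0$ and in a bounded multiple of the box. The derivative of $\Q$ along it is $|u_{\leq0}|^2\geq\Q$. So after scaling the box to a unit cube, the gradient of $\Q$ in the variables $v_{\leq0}$ is $\gg L$ at such points. The quadric has bounded area in the cube. Hence for each $v_+$ these fluxes have measure $O(\Xi/L)$ on $\Q=X$. By~\eqref{star} with $\theta\asymp L^{-\eta'}$, this part contributes $O(L^{b/2-1-\eta'})$ for each group.

On the support of $\vartheta'\chi_i$ we have $|u_\nu|\gg L^{1/2-\eta'}$ and $\tau_i\leq L^{-\eta}$. Let $\xi=-\tau_i\pa/\pa\tau_i$, acting in the parametrization of Lemma~\ref{jac}. Where $\Q\leq3L$,
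\begin{equation}\label{radial}
\xi\Q=2\sum_{\mu\geq1}(\xi\log\lambda_\mu)|u_\mu|^2+O(\tau_iL)\gg L^{1-2\eta'},\qquad\xi^2\Q=O(L).
\end{equation}
Here we used $\xi\log\lambda_\mu\geq0$ and $\xi\log\lambda_\nu=\alpha_i\geq1$. So on this support the equation $\Q=X$ has at most one solution $\tau_i$, the other variables being fixed.

By the area formula, this part of $\ell(v_+,X)$ is the integral of $\chi\chi_i\vartheta'F^\pm/\xi\Q$ over the other variables. The numerator is Lipschitz along $\xi$. Both it and its $\xi$-derivative satisfy the bound~\eqref{Fbound}. By~\eqref{radial}, the $X$-derivative of the integrand is at most $L^{6\eta'-2}$ times that bound.

The bound changes by a bounded factor on a unit interval of $\log\tau_i$. We may therefore estimate its value at the solution by its integral in $d\tau_i/\tau_i$, after enlarging $C_0$. We now sum over $v_+$ by~\eqref{star} and integrate. Each $\log\tau_j$ with $\alpha_j>0$ ranges over an interval of length $O(\log L)$, and the other $\tau_j$ give convergent integrals. The result is $O(L^{b/2-2+6\eta'}\log^lL)$. Multiplying by $X-L\leq\kappa L$ proves the lemma. \qed

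{\bf Proof of Theorem~\ref{general}.} By Lemmas~\ref{slice} and~\ref{stable}, up to a negligible error,
\begin{equation}\label{avg}
\sum_{i\geq1}\sum_{\Q(v)=L}f_i(v)=\frac1{\kappa L}\sum_{v_+}\rho(v_+)\int_{L\leq\Q\leq(1+\kappa)L}\chi(1-\chi_0)F^\pm\,ds\,du_0.
\end{equation}
If $\nu=\bar\nu$, the right side is $O(\kappa^{-1}L^{b/2-1-\eta})$, by~\eqref{star} and the improved form of~\eqref{Fbound}. This is negligible.

Let $\nu<\bar\nu$. On the support of $\chi_0$ we have $\beta\leq L^{-1/4}$. So by~\eqref{star} and~\eqref{Fbound}, we may replace $1-\chi_0$ by $1$ in~\eqref{avg}. Scaling $v$ by $d'$ and using~\eqref{rho}, we find that the term $\rho_d$ contributes
\[
\frac{d'^{\,b-b_+}}{\kappa L}\Big(M_{\phi_d}^\pm\big((1+\kappa)L/d'^2\big)-M_{\phi_d}^\pm(L/d'^2)\Big).
\]
By Proposition~\ref{volume}, this equals
\[
\V(L)\,d'^{\,-b_+}\,\mathsf b^\pm_{\phi_d}(\log L-2\log d')
\]
with an error $O\big(d^{1-b/2+2\delta_1}L^{b/2-1}(\kappa\log^lL+\kappa^{-1}L^{-\delta_1})\big)$. The sum of the errors over $d$ is negligible.

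We define $B_d^\pm(L;Y)$ to be the sum of $d'^{\,-b_+}\mathsf b^\pm_{\phi_d}(Y-2\log d')$ over all cones and all levels $1\leq\nu<\bar\nu$. Its coefficients are $O(d^{1-b/2}\log^m(2d))$. With Lemma~\ref{bulk}, this proves the formula for $\N^\pm$. Statements (1) and (2) follow from Proposition~\ref{volume} and the value of $\phi_d$ in the unimodular case. Statement (3) follows from Lemma~\ref{delta}(3).

Finally, a nondegenerate vacuum is isolated, and every other component contains a degenerate vacuum. Each flux has boundedly many components in a cone. So it suffices to bound the number of fluxes of degenerate vacua. We repeat the argument with characteristic functions of sets of such fluxes in place of the $f_i$.

In Lemma~\ref{bulk}, these fluxes form a cone of measure zero by Sard's theorem, so the main term vanishes. In Lemma~\ref{slice}, the part where $\vartheta'<1$ is negligible, as in the proof of Lemma~\ref{stable}. On the rest, \eqref{radial} shows that $\Q=L$ is a smooth hypersurface in the space of $(s,u_0)$. The degenerate vacua on it are the critical points of its map to the quadric. By Sard's theorem, the main term vanishes again. \qed

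\begin{rem}\label{open}
The last argument also shows that the vacua over a proper subvariety of $S$ are negligible. So $S$ may be replaced by a Zariski open subset.
\end{rem}

\section{The boundary term for Calabi-Yau threefolds}\label{ex}

We prove Theorem~\ref{examples}. In both cases the essential charts have $l=m$ and $V=H_1\otimes\dots\otimes H_m$, where $H_j$ depends only on $z_j$ and has graded pieces of rank one. We take $g$ to be the tensor product of the frames $\lambda a_j$ of the $H_j$. The blocks are then lines, indexed by weights $\mathbf i=(i_1,\dots,i_m)$, and $\lambda_{\mathbf i}=\prod y_j^{i_j/2}$. The matrix $a_j$ is smooth in $y_j^{-1/2}$. By the nilpotent orbit theorem, $\pa a_j/\pa x_j=-a_jN_j$ at $y_j=\infty$.

Fix a face. Call a row {\it deep} if its normalizing factor $\lambda_\nu/\lambda_\mu$ vanishes on the face. Let $\tilde u$ be the part of $u$ in the blocks $\mu'\geq-\nu$ for which $\lambda_{-\nu}/\lambda_{\mu'}$ does not vanish on the face. Suppose that $y_j=\infty$ there. By~\eqref{Phi}, \eqref{schwarz} and~\eqref{deep}, two columns of the normalized matrix are as follows:
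\[
\begin{array}{c|cc}
&\text{deep rows}&\text{other rows}\\ \hline
\pa/\pa x_j&-\frac12a_jN_ja_j^{-1}\tilde u&0\\
y_j\,\pa/\pa y_j&0&\frac12i_ju_{\mathbf i}
\end{array}
\]
If all $y_j$ are infinite, it follows that $\Delta_\nu$ vanishes unless there are exactly $m$ deep rows. In that case it is the product of an $x$-determinant and a $y$-determinant.

\medskip
{\bf Proof of Theorem~\ref{examples}(1).} Here $H_1=H^3(X)$ and $H_2=H^1(Y)$. If the monodromy of $H_1$ is not maximal unipotent, then $N_1^2=0$, because $H_1$ has rank four. Then $(N_1+N_2)^3=0$, and the chart gives no boundary term.

So let the weights be $i_1=\pm1,\pm3$ and $i_2=\pm1$. If there is no deep row, the column $\pa/\pa x_j$ of an infinite $y_j$ vanishes. This covers the faces where $y_1$ is finite. If $y_2$ is finite, or if $z_2$ is an interior point, the deep rows can only be the two rows with $i_1=-3$. Only the column $\pa/\pa x_1$ meets them, so again $\Delta_\nu=0$.

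Let $y_1=y_2=\infty$. The two deep rows are $(-3,-1)$ and one of $(-3,1)$, $(-1,-1)$. In the first case $\tilde u$ has weight $(-1,-1)$, and the row $(-3,1)$ is zero. In the second case $\tilde u$ has weights among $(-3,1)$ and $(1,-1)$. The $x$-determinant is then a nonzero multiple of the product of these two components of $\tilde u$. Both are present only on the face of codimension one along which $y_2\asymp y_1^2$. On it, $\Delta_\nu$ is a nonzero multiple of $u_{(-3,1)}^2u_{(1,-1)}^2$. Thus $B^\pm$ are constants, and one of them is zero.

By~\eqref{poly}, only the values on this face matter, so we may keep leading terms. Let $p_1,p_2$ be the integer coordinates of $v$ of weights $(3,-1)$ and $(-1,1)$. Let $p_1',p_2'$ be its coordinates of weights $(-3,1)$ and $(1,-1)$, taken in the $h$-orthogonal splitting and normalized by the dual lattice bases. Then $\Q=p_1p_1'+p_2p_2'$. The ratios $p_1'/p_1$ and $p_2'/p_2$ are asymptotic to positive multiples of $y_1^3/y_2$ and $y_2/y_1$. Over the two cones adjacent to the face, $(|p_1'|,|p_2'|)$ therefore covers the quadrant once.

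Let $e'$ be the width of the cusp of $H_2$. Varying $x_1$ and $x_2$ moves the two deep coordinates of $v$ with Jacobian $ee'|p_1'p_2'|$. The volume with $\Q\leq X$ is thus asymptotic to
\[
ee'\sum_{p_1,p_2\neq0}\ \int_{\substack{t_1,t_2>0\\|p_1|t_1+|p_2|t_2\leq X}}t_1t_2\,dt_1dt_2
=ee'\,(2\zeta(2))^2\frac{X^4}{4!}=\frac{ee'}{144}\cdot\frac{(2\pi X)^4}{4!}.
\]
On a cover of $\mi_{1,1}$, the sum of the widths is half the degree. Hence $B^++B^-=\sum e/288$.

To find the sign, we use the $SL_2$-orbit theorem~\cite{Sch}. The limiting Hodge structure, and with it the sign of $\Delta_\nu$ on the face, is that of ${\rm Sym}^3H^1\otimes H^1$. There a flux is a polynomial $W(z_1,z_2)$, and vacua with $W\neq0$ are the critical points of $|W|^2/(y_1^3y_2)$. Since $m=2$, the sign of a vacuum is that of the Hessian determinant. The flux $W=z_1^3+z_1^2+z_1z_2-z_2$ has the required weights and has a vacuum at $z_1=z_2=\sqrt{-1}$. Minimizing in $z_2$ leaves the function
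\[
8\big(x_1+1+(x_1^3-x_1^2-x_1)/y_1^2\big),
\]
which has a saddle at $(x_1,y_1)=(0,1)$. So the sign is negative, and $B^+=0$.

Finally, $E=(H^{2,1}\otimes H^{1,0})\oplus(H^{3,0}\otimes H^{0,1})$ and $\int_{\mi_{1,1}}c_1(H^{1,0})=1/24$. This gives the formula for $\iota$. For the mirror quintic, on the usual orbifold line, $\deg H^{3,0}=1/5$, $\deg H^{2,1}=2/5$ and $e=5$~\cite{COGP,EKMZ}. So $\iota=-\frac1{120}-\frac5{288}$. Also $(2\pi)^4/(3!\,\zeta(4))=240$, which gives the stated value. \qed

\medskip
{\bf Proof of Theorem~\ref{examples}(2).} Take the Borcea-Voisin threefolds~\cite{V} built from an elliptic curve and a K3 surface with an involution whose anti-invariant lattice is $T=\langle2\rangle^{2}\oplus\langle-2\rangle$. The Nikulin invariants are $(19,3,1)$, so all the fixed curves are rational. Hence $H^3=T\otimes H^1$ over the rationals, and $h^{2,1}=2$. Since $T$ is isotropic, its variation is the symmetric square of the standard one on a modular curve. By Remark~\ref{open}, we may work on a product of three modular curves, with
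\[
V={\rm Sym}^2H^1\otimes H^1\otimes H^1.
\]
The weights are $i_1=0,\pm2$ and $i_2,i_3=\pm1$.

Consider a face of codimension two which corresponds to an open set of directions in the wall $y_1=y_2y_3$, with $y_2>y_3>1$. Choose $\nu$ so that the deep rows are
\[
(-2,-1,-1),\qquad(-2,-1,1),\qquad(-2,1,-1),
\]
and $\tilde u$ has the two weights $(0,-1,-1)$ and $(-2,1,1)$. The operator $N_1$ sends the first of these to the first deep row. The operators $N_2$ and $N_3$ send the second to the other two deep rows. So the $x$-determinant is not identically zero. The remaining rows have weights $(0,-1,-1)$, $(-2,1,1)$ and $(0,-1,1)$. These are linearly independent, so the $y$-determinant is not identically zero either.

On a face of codimension three, $\tilde u$ has a single weight $\mathbf i$, with $\lambda_{\mathbf i}<1$. If no $N_j$ kills it, then $i_1\geq0$ and $i_2=i_3=1$, which is a contradiction. So $\Delta_\nu=0$ there. By Proposition~\ref{volume}, $\deg P=1$. Theorem~\ref{main} with $k=6$ completes the proof. \qed

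\section{Appendix}

Here we prove Proposition~\ref{frame}. We work on the sector $y_1\geq\dots\geq y_l\geq1$ and put $t_j=(y_{j+1}/y_j)^{1/2}$. Let $W^j$ be the weight filtration of $N_1+\dots+N_j$, centered at $0$. We use four known facts. In applying them, the variables $w$ are treated as punctured variables with trivial monodromy.

\begin{enumerate}
\item[(a)] The Hodge filtration is $F=e^{\sum z_jN_j}e^{\Gamma(q,w)}F_0$, where $\Gamma$ is holomorphic and commutes with $N_j$ on $q_j=0$~\cite[\S2]{CK}.
\item[(b)] Each $N_i$ preserves $W^j$, and lowers it by two if $i\leq j$. There is a rational splitting $V=\bigoplus V_{\mathbf k}$, $\mathbf k\in\Z^l$, with $W^j_c=\bigoplus_{k_j\leq c}V_{\mathbf k}$. There is also a complex splitting of this kind which splits $F_0$~\cite{CKS,Ka}.
\item[(c)] If $\epsilon(t)$ acts on $V_{\mathbf k}$ by $t^{-\mathbf k}$, then $h(v,v)\asymp|\epsilon(t)v|^2$ uniformly~\cite[Theorem 5.21]{CKS}, \cite[Theorem 3.4.1]{Ka}.
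\item[(d)] The sector is covered by finitely many sets, on each of which $h$ is Minkowski reduced, up to constants, in a fixed rational basis~\cite[Theorem 1.5 and its proof]{BKT}.
\end{enumerate}
In a reduced basis, $h$ is comparable to its diagonal and $|h(e_i,e_j)|\ll h(e_i,e_i)$. So (d) implies
\begin{equation}\label{red}
|h(u,v)|\ll h(u,u)\qquad\text{for fixed rational }u\neq0\text{ and }v.
\end{equation}

We first show that $\hat h=h(\epsilon^{-1}\cdot,\epsilon^{-1}\cdot)$ is smooth up to $t\in[0,1]^l$. If an operator preserves all the $W^j$, its conjugate by $\epsilon(t)$ is a polynomial in $t$. This applies to $N_j$ and to $\Gamma(0,w)$. The conjugate of $y_jN_j$ is also a polynomial, by (b) and $y_j=(t_j\cdots t_l)^{-2}$.

Write $\Gamma=\Gamma(0,w)+\sum_j\Gamma_j$, where
\[
\Gamma_j=\Gamma|_{q_1=\dots=q_{j-1}=0}-\Gamma|_{q_1=\dots=q_j=0}.
\]
Then $\Gamma_j$ is divisible by $q_j$, and by (a) it preserves $W^1,\dots,W^{j-1}$. So its conjugate involves negative powers only of $t_j,\dots,t_l$. The function $q_j(t_j\cdots t_l)^{-M}$ is smooth on the closed cube for every $M$. Hence the conjugate of $\Gamma$ is smooth.

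The two splittings in (b) differ by an automorphism $\pi$ preserving all the $W^j$. Since $\pi\epsilon\pi^{-1}$ fixes $F_0$, we have $\epsilon F_0=(\epsilon\pi\epsilon^{-1})\pi^{-1}F_0$, which is smooth. Therefore the filtration $\epsilon F$ is smooth on the closed cube.

Since $(W^j_c)^\perp=W^j_{-c-1}$, we have $\dim V_{\mathbf k}=\dim V_{-\mathbf k}$. Also $Q(V_{\mathbf k},V_{\mathbf k'})=0$ unless $\mathbf k+\mathbf k'\geq0$. So $Q(\epsilon^{-1}\cdot,\epsilon^{-1}\cdot)$ is a polynomial in $t$. By (c), $\hat h$ stays in a compact set of positive forms. The Hodge decomposition of $\epsilon F$ is orthogonal for $\hat h$, so it does not degenerate on the boundary. It follows that the Weil operator of $\epsilon F$, and hence $\hat h$, is smooth.

Next we subdivide the orthant of the variables $\log(1/t_j)$ into rational simplicial cones, on each of which the functions $1$ and $t^{-\mathbf k}$ are totally ordered. Integral generators of such a cone give the coordinates $\tau$ and statement (1). Let the $\lambda_\mu$ be these functions in increasing order, and let the $V_{\mathbf k}$ be the blocks. The properties of $Q$ just noted give $W_\mu^\perp=W_{-\mu-1}$. If all partial sums of the $N_j$ have cube zero, then $|k_j|\leq2$, and so $\lambda_{\bar\nu}\leq y_1$.

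Write $\hat h=\hat a^T\hat a$ with $\hat a$ smooth and block upper triangular. Put $a=\lambda^{-1}\hat a\lambda$. Then $h(v,v)=|\lambda av|^2$, and for $\mu\leq\mu'$ the blocks of $h$ are
\[
h_{\mu\mu'}=\sum_{\mu''\leq\mu}\lambda_{\mu''}^2\,a_{\mu''\mu}^Ta_{\mu''\mu'}.
\]
By~\eqref{red}, the left side is $O(\lambda_\mu^2)$. By induction on $\mu$, the matrix $a$ is bounded. Thus the smooth function $\hat a_{\mu\mu'}$ is bounded by a multiple of the monomial $\lambda_\mu/\lambda_{\mu'}$. By Taylor's theorem it is divisible by this monomial, and so $a$ is smooth. Passing to a basis of $V_\Z$ adapted to the flag $W_\mu$ multiplies $a$ by a constant triangular matrix. This proves (2) and (3).

In even weight, $gCg^{-1}=g^{-T}Qg^{-1}$ is an orthogonal involution whose blocks vanish for $\mu+\mu'<0$. So its only nonzero blocks are those with $\mu+\mu'=0$. These equal the corresponding blocks of $a^{-T}Qa^{-1}$, which are smooth. The closed cone is contractible. Hence we can multiply $a$ on the left by a smooth block diagonal orthogonal matrix, so that the blocks $(\mu,-\mu)$ with $\mu\neq0$ become identities and the middle block becomes constant. This proves (4). \qed

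\end{document}
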